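\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Rem}[Theorem]{Remark}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{Im}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\msN}{\mathscr{N}}
\newcommand{\msA}{\mathscr{A}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\ovot}{\bar{\otimes}}

\begin{document}

\title{Amenability and strong amenability for dynamical von Neumann algebras and coideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
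Let $\G$ be an arbitrary locally compact quantum group. We prove that an inclusion $A\subseteq B$ of $\G$-$W^*$-algebras admits an equivariant conditional expectation if and only if $L^2(A)$ is equivariantly weakly contained in $L^2(B)$. For the inclusion $\C\subseteq L^\infty(\G)$, this says that $\G$ is amenable if and only if its dual is coamenable, which settles a long-standing problem. Combining the result with equivariant Morita theory, we extend De Ro's characterization of equivariantly injective coideals from compact quantum groups to all locally compact quantum groups: a coideal is $\G$-injective if and only if it is the range of an equivariant conditional expectation and its dual coideal is relatively amenable. The main tool is a Schur test for operator valued weights.
\end{abstract}
\maketitle

\section{Introduction}

Given a locally compact quantum group $\G$, every right coideal von Neumann algebra $L^\infty(\K\backslash\G)\subseteq L^\infty(\G)$ comes with a dual coideal $L^\infty(\check\K)\subseteq L^\infty(\check\G)$. In \cite{DR24b}, De Ro showed that the crossed product of the first is equivariantly Morita equivalent to the second. Building on work of Anderson-Sackaney and Khosravi \cite{AK24}, he deduced the following result.

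\begin{Theorem}[{\cite[Theorem 4.5]{DR24b}}]\label{compact}
For a compact quantum group $\G$, the following are equivalent:
\begin{enumerate}
\item $\ell^\infty(\check\K)$ is $\check\G$-amenable.
\item $\ell^\infty(\check\K)$ is $\check\G$-injective.
\item $L^\infty(\K\backslash\G)$ is inner $\G$-amenable.
\item $L^\infty(\K\backslash\G)$ is $\G$-injective.
\item $\K$ is a compact quasi-subgroup and $\ell^\infty(\check\K)$ is relatively amenable in $\ell^\infty(\check\G)$.
\end{enumerate}
\end{Theorem}

It follows that, for a closed quantum subgroup $\Hh$ of a compact quantum group $\G$, relative amenability of $\ell^\infty(\check\Hh)$ is equivalent to coamenability of $\Hh\backslash\G$ \cite[Corollary 4.8]{DR24b}. This answered \cite[Question 8.1]{KKSV22}.

The aim of this paper is to remove the compactness assumption. There are two obstacles. First, a compact quasi-subgroup amounts to an equivariant conditional expectation $L^\infty(\G)\to L^\infty(\K\backslash\G)$. Such a map is automatically normal when $\G$ is compact, but in general it is not, and it has no Jones projection. Second, for the trivial subgroup of a locally compact quantum group, the question from \cite{KKSV22} becomes the problem of whether amenability of $\check\G$ implies coamenability of $\G$. Both obstacles lead to a comparison of the following two notions.

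\begin{Def}[{\cite[Definition 4.1]{DCDR24}}]
An inclusion $A\subseteq B$ of $\G$-$W^*$-algebras is called $\G$-amenable if there is a $\G$-equivariant conditional expectation $B\to A$. It is called strongly $\G$-amenable if $L^2(A)$ is weakly contained in $L^2(B)$ as a $\G$-$A$-$A$-correspondence.
\end{Def}

The second property implies the first \cite[Theorem 4.3]{DCDR24}. The converse was known in the following cases:
\begin{itemize}
\item for trivial $\G$, by \cite[Corollary A.2]{BMO20}, which rests on work of Haagerup and Pisier \cite{Haa93,Pis95};
\item for a locally compact group $G$ and the inclusion $\alpha(A)\subseteq A\ovot L^\infty(G)$, by \cite{BC22,DCDR24};
\item for compact or discrete $\G$ and $\sigma$-finite $B$, by \cite[Theorems 3.1 and 3.5]{DCDR25}, which extends Tomatsu's theorem \cite{Tom06}.
\end{itemize}
The general case, and already the case $\C\subseteq L^\infty(\G)$, is recorded as open in \cite{DR26,CDK26}. Our first result settles it, with no assumption on $\G$, $A$ or $B$.

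\smallskip
\noindent\textbf{Theorem \ref{strong}.} \textit{An inclusion of $\G$-$W^*$-algebras is $\G$-amenable if and only if it is strongly $\G$-amenable.}

\smallskip
\noindent\textbf{Corollary \ref{duality}.} \textit{A locally compact quantum group is amenable if and only if its dual is coamenable.}
\smallskip

We call a coideal \emph{complemented} if it is the range of an equivariant conditional expectation, and \emph{tempered} if the unitary implementation of the action on it is weakly contained in the regular representation. Theorem \ref{compact} then takes the following form in general.

\smallskip
\noindent\textbf{Theorem \ref{main}.} \textit{For every locally compact quantum group $\G$, the following are equivalent:}
\begin{enumerate}
\item \textit{$L^\infty(\check\K)$ is injective and $\check\G$-amenable.}
\item \textit{$L^\infty(\check\K)$ is $\check\G$-injective.}
\item \textit{$L^\infty(\check\K)$ is injective and $L^\infty(\K\backslash\G)$ is inner $\G$-amenable.}
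\item \textit{$L^\infty(\K\backslash\G)$ is $\G$-injective.}
\item \textit{$L^\infty(\K\backslash\G)$ is complemented and $L^\infty(\check\K)$ is relatively amenable.}
\item \textit{$L^\infty(\K\backslash\G)$ is complemented and $L^\infty(\check\K)$ is tempered.}
\item \textit{$L^\infty(\K\backslash\G)$ and $L^\infty(\check\K)$ are both complemented.}
\end{enumerate}
\smallskip

The equivalence of $(1)$--$(4)$ is immediate from \cite{DR24a,DR24b}; the new content is their equivalence with $(5)$--$(7)$. For compact $\G$, injectivity of $L^\infty(\check\K)$ is automatic and Theorem \ref{compact} is recovered. We also obtain a locally compact version of the answer to \cite[Question 8.1]{KKSV22}.

\smallskip
\noindent\textbf{Corollary \ref{subgroup}.} \textit{If $\Hh$ is an amenable closed quantum subgroup of a locally compact quantum group $\G$, then $L^\infty(\check\Hh)$ is relatively amenable if and only if it is tempered.}
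\smallskip

The outline of the proof of Theorem \ref{strong} comes from the non-equivariant case \cite{Haa93,Pis95,BMO20}. One compares the norms of certain cone-preserving operators by complex interpolation, and one concludes with the Hahn--Banach theorem and the maximality of self-polar forms \cite{Wor74,PW75}. In \cite{DCDR25}, De Commer and De Ro adapted the interpolation method to compact quantum groups. Here we work with the unbounded operator valued weight $B\rtimes\G\to B$. The new ingredient is Proposition \ref{schur}, which produces the interpolating functions explicitly from a modular flow. It is modelled on the converse of the classical Schur test for positive kernels \cite{Gag65}.

\section{Preliminaries}

Inner products are anti-linear in the first variable, and $\omega_{\xi,\eta}=\langle\xi,\,\cdot\,\eta\rangle$. Inclusions of von Neumann algebras are unital and normal. A conditional expectation is a unital completely positive (ucp) projection; it need not be normal or faithful. If $F$ is ucp and $Q$ is a von Neumann algebra, then $F\otimes\id_Q$ denotes the ucp map determined by $(\id\otimes\omega)(F\otimes\id)=F\circ(\id\otimes\omega)$ for $\omega\in Q_*$. We freely use multiplicative domains. In particular, a unitary that a ucp map sends to a unitary lies in its multiplicative domain.

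\subsection{Von Neumann algebras}
We refer to \cite{Tak03} for the facts in this subsection and the next. Let $(L^2(B),\pi_B,J_B,L^2(B)^+)$ be the standard form of $B$. Put $\rho_B(b)=J_B\pi_B(b)^*J_B$ and $a\xi b=\pi_B(a)\rho_B(b)\xi$.

For $\xi\in L^2(B)^+$, let $s(\xi)$ be the support of $\omega_{\xi,\xi}|_B$. These supports are exactly the $\sigma$-finite projections, which form a net increasing to $1$. If $p=s(\xi)$, then $pL^2(B)p=L^2(pBp)$, and $\{b\xi b^*:b\in pBp\}$ is dense in $pL^2(B)^+p$. If $\eta$ and $\xi-\eta$ lie in $L^2(B)^+$, then $s(\eta)\le s(\xi)$.

A normal semifinite faithful (nsf) weight $\varphi$ has a canonical GNS-map $\Lambda=\Lambda_\varphi:\msN_\varphi\to L^2(B)$, a modular operator $\nabla$ and a modular group $\sigma$. If $b$ is entire for $\sigma$, $y\in\msN_\varphi$, $w\in\msN_\varphi\cap\msN_\varphi^*$ and $\eta\in D(\nabla^{iz})$, then
\begin{equation}\label{modular}
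\Lambda(yb)=\Lambda(y)\sigma_{i/2}(b),\qquad \nabla^{iz}(\eta b)=(\nabla^{iz}\eta)\sigma_z(b),\qquad J\Lambda(w^*)=\nabla^{1/2}\Lambda(w).
\end{equation}

\subsection{Operator valued weights}
Let $T$ be an nsf operator valued weight from $\tilde B$ to $B\subseteq\tilde B$ \cite{Haa79}. Put
$$\msN_T=\{x\in\tilde B: T(x^*x)\text{ is bounded}\},\qquad \msA_T=\msN_T\cap\msN_T^*.$$
Then $\msA_T$ is a $\sigma$-weakly dense $*$-subalgebra of $\tilde B$ and a $B$-bimodule. For an nsf weight $\varphi$ on $B$, the weight $\tilde\varphi=\varphi\circ T$ is nsf, and
$$\sigma_t^{\tilde\varphi}|_B=\sigma_t^\varphi,\qquad T\circ\sigma_t^{\tilde\varphi}=\sigma_t^\varphi\circ T.$$
For a projection $p\in B$, the restriction of $T$ to $p\tilde Bp$ is an nsf operator valued weight to $pBp$. The sets $\{y:T(y^*y)\le c1\}$ are $\sigma$-weakly closed, because a normal weight is the supremum of the normal positive functionals that it dominates.

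\subsection{Locally compact quantum groups}
Let $\G$ be a locally compact quantum group \cite{KV03}. We use the conventions of \cite{DCDR24,DR24b}. On $L^2(\G)$, we abbreviate
$$M=L^\infty(\G),\qquad \hat M=L^\infty(\hat\G),\qquad \check M=L^\infty(\check\G)=\hat M'.$$
The algebras $M$ and $\hat M$ generate $B(L^2(\G))$. The multiplicative unitaries are $V=\check W\in\check M\ovot M$, $W\in M\ovot\hat M$ and $\check V\in M'\ovot\check M$. The coproducts $\Delta$ and $\check\Delta$ extend to $B(L^2(\G))$ by
\begin{align*}
\Delta_r(z)&=V(z\otimes1)V^*,&\Delta_l(z)&=W^*(1\otimes z)W,\\
\check\Delta_r(z)&=\check V(z\otimes1)\check V^*,&\check\Delta_l(z)&=V^*(1\otimes z)V.
\end{align*}
Let $J$ and $\check J$ be the modular conjugations of $M$ and $\check M$, and let $R$ be the unitary antipode. A unimodular multiple $u$ of $J\check J$ is a self-adjoint unitary with
$$uMu=M',\qquad u\hat Mu=\check M,\qquad (u\otimes1)V(u\otimes1)=W_{21}.$$
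The map $\Ad u$ identifies $\G$ with the dual of $\check\G$, whose function algebra is $M'$. We write $\check\Phi$ for the left Haar weight of $\check\G$ and $\check\Lambda$ for its GNS-map.

The quantum group $\G$ is \emph{amenable} if there is a state $m$ on $M$ with $(m\otimes\id)\Delta(x)=m(x)1$ for all $x\in M$. The dual $\check\G$ is \emph{coamenable} if there is a state $\epsilon$ on $C_0(\check\G)$ with $(\epsilon\otimes\id)(V)=1$. Coamenability of $\check\G$ and of $\hat\G$ are equivalent, and they imply amenability of $\G$ \cite{BT03}.

\subsection{Dynamical von Neumann algebras and crossed products}\label{crossed}
A \emph{$\G$-$W^*$-algebra} $(B,\beta)$ is a von Neumann algebra with a right coaction $\beta:B\to B\ovot M$. Its crossed product is
$$B\rtimes\G=(\beta(B)\cup 1\otimes\check M)''=\{z\in B\ovot B(L^2(\G)):(\beta\otimes\id)(z)=(\id\otimes\Delta_l)(z)\}.$$
It carries the adjoint $\G$-action $\id\otimes\Delta_r$ and the dual $\check\G$-action $\hat\beta=\id\otimes\check\Delta_r$. The fixed point algebra of $\hat\beta$ is $\beta(B)$. If $\phi:B\to A$ is an equivariant ucp map, the second description shows that $\phi\otimes\id$ maps $B\rtimes\G$ into $A\rtimes\G$, equivariantly for both actions.

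The map $\Delta_l$ is an isomorphism of $B(L^2(\G))$ onto $M\rtimes\G$. It restricts to $\Delta$ on $M$ and to $\check x\mapsto1\otimes\check x$ on $\check M$. It transports $\Delta_r$ and $\check\Delta_r$ to the adjoint and the dual action. See \cite[Section 2]{DR24a}.

We need the following results of Vaes \cite[Sections 2 and 3]{Vae01}; see \cite[Section 1]{DCDR24} for the present conventions. The map
$$T=(\id\otimes\check\Phi)\circ\hat\beta$$
is an nsf operator valued weight from $B\rtimes\G$ to $\beta(B)\cong B$. One can identify $L^2(B\rtimes\G)=L^2(B)\otimes L^2(\G)$ so that
\begin{equation}\label{vaes}
\Lambda_{\tilde\varphi}((1\otimes\check x)\beta(b))=\Lambda_\varphi(b)\otimes\check\Lambda(\check x),\qquad J_{B\rtimes\G}=U_\beta(J_B\otimes\check J).
\end{equation}
Here $\varphi$ is an nsf weight on $B$, $b\in\msN_\varphi$ and $\check x\in\msN_{\check\Phi}$. The unitary $U_\beta\in B(L^2(B))\ovot M$ is the \emph{unitary implementation} of $\beta$. For $(M,\Delta)$ it equals $V$.

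\subsection{Equivariant correspondences}\label{corr}
A \emph{$\G$-$A$-$B$-correspondence} \cite{DCDR24} is an $A$-$B$-correspondence $(\mcH,\pi,\rho)$ together with a unitary $\G$-representation $U\in B(\mcH)\ovot M$ such that
$$(\pi\otimes\id)\alpha(a)=U(\pi(a)\otimes1)U^*,\qquad(\rho\otimes R)\beta(b)=U^*(\rho(b)\otimes1)U.$$
An example is $(L^2(B),\pi_B,\rho_B,U_\beta)$. The correspondence is a \emph{$\G$-Morita correspondence} if $\pi$ and $\rho$ are faithful and $\pi(A)=\rho(B)'$.

Write $U(\omega)=(\id\otimes\omega)(U)$. One correspondence is \emph{weakly contained} in another if every finite sum $\sum_j\pi(a_j)U(\omega_j)\rho(b_j)$ has norm on the first at most its norm on the second. Here $\omega_j\in L^1(\G)$, and $a_j,b_j$ range over the closed linear spans of the slices of $\alpha(A)$ and $\beta(B)$.

Following \cite[Definition 6.6]{DCDR24}, $(A,\alpha)$ is \emph{(strongly) $\G$-amenable} if the inclusion $\alpha(A)\subseteq A\ovot M$ is, for the action $\id\otimes\Delta$. It is \emph{(strongly) inner $\G$-amenable} if $\alpha(A)\subseteq A\rtimes\G$ is (strongly) $\G$-amenable for the adjoint action.

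It is \emph{$\G$-injective} if equivariant complete contractions into $A$ extend along equivariant complete isometries. This holds if and only if $A$ is injective and $\G$-amenable \cite[Proposition 3.10]{DR24a}. It is also equivalent to $\G$-amenability of the inclusion $A\otimes1\subseteq B(L^2(A))\ovot M$, for the action implemented by $U_{\alpha,13}V_{23}$. Strong $\G$-amenability of this last inclusion is called \emph{strong $\G$-injectivity}; see \cite[Section 1]{DR26}.

\section{A Schur test for operator valued weights}

No quantum groups appear in this section. We fix an nsf operator valued weight $T$ from $\tilde B$ to $B$. The operators in the first lemma are standard, cf.\ \cite{EN96}.

\begin{Lem}\label{L}
For $x\in\msN_T$, there is a unique bounded operator $L_x:L^2(B)\to L^2(\tilde B)$ such that $L_x\Lambda_\varphi(b)=\Lambda_{\tilde\varphi}(xb)$ for every nsf weight $\varphi$ on $B$ and every $b\in\msN_\varphi$. For $a,b\in B$,
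$$L_x^*L_x=\pi_B(T(x^*x)),\qquad L_{axb}=\pi_{\tilde B}(a)L_x\pi_B(b),\qquad L_x\rho_B(b)=\rho_{\tilde B}(b)L_x.$$
\end{Lem}
\begin{proof}
Fix $\varphi$. Since $\|\Lambda_{\tilde\varphi}(xb)\|^2=\varphi(b^*T(x^*x)b)$, the formula defines a bounded operator $L_x^\varphi$ satisfying the first two identities. The third follows for entire $b$ from \eqref{modular} and $\sigma^{\tilde\varphi}|_B=\sigma^\varphi$, and then for all $b$ by density.

Given $\varphi_1$ and $\varphi_2$, apply this to $x\otimes1$, to the operator valued weight $T\otimes\id$ on $M_2(\tilde B)$, and to the balanced weight $\varphi_1\oplus\varphi_2$ on $M_2(B)$. The GNS-map of the balanced weight is $[b_{ij}]\mapsto[\Lambda_{\varphi_j}(b_{ij})]\in M_2(L^2(B))$, and likewise for $\tilde\varphi_1\oplus\tilde\varphi_2$. So the resulting operator acts as $L_x^{\varphi_j}$ on the $j$-th column. It commutes with right multiplication by the matrix units, whence $L_x^{\varphi_1}=L_x^{\varphi_2}$.
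\end{proof}

\begin{Def}
For $x,y\in\msA_T$, we put
$$R_y=J_{\tilde B}L_{y^*}J_B,\qquad\Theta_T(y,x)=R_y^*L_x\in B(L^2(B)),\qquad\Theta_T(x)=\Theta_T(x,x).$$
\end{Def}

The map $\Theta_T$ is sesquilinear, and $R_y^*R_y=\rho_B(T(yy^*))$. Formally, $\Theta_T(y,x)\xi=T(x\xi y^*)$. If $\tilde B=B$ and $T=\id$, then $\Theta_T(y,x)=\pi_B(x)\rho_B(y^*)$.

\begin{Lem}\label{theta}
Let $x,y\in\msA_T$.
\begin{enumerate}
\item For $a,b,c,d\in B$, we have $\Theta_T(cyd,axb)=\pi_B(a)\rho_B(c^*)\Theta_T(y,x)\pi_B(b)\rho_B(d^*)$.
\item Let $\xi\in L^2(B)^+$ and $p=s(\xi)$. Let $\Lambda$ and $\nabla$ belong to the nsf weight $\omega_{\xi,\xi}\circ T$ on $p\tilde Bp$. Then
$$\langle\xi,\Theta_T(y,x)\xi\rangle=\langle\nabla^{1/4}\Lambda(pyp),\nabla^{1/4}\Lambda(pxp)\rangle.$$
\item $\Theta_T(x)$ preserves $L^2(B)^+$, commutes with $J_B$, and satisfies $\Theta_T(x)^*=\Theta_T(x^*)$.
\end{enumerate}
\end{Lem}
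\begin{proof}
$(1)$ Lemma \ref{L} gives $R_{cyd}=\rho_{\tilde B}(d)R_y\rho_B(c)$ and $R_y\pi_B(a)=\pi_{\tilde B}(a)R_y$. The formula follows.

$(2)$ By $(1)$, we may assume $x=pxp$ and $y=pyp$. Let $\chi$ be the sum of $\omega_{\xi,\xi}$ and an nsf weight on $p^\perp Bp^\perp$. Then $p$ lies in the centralizers of $\chi$ and $\tilde\chi$, and $\xi=\Lambda_\chi(p)$. Hence
$$L_x\xi=\Lambda_{\tilde\chi}(x),\qquad R_y\xi=J_{\tilde B}\Lambda_{\tilde\chi}(y^*)=\nabla_{\tilde\chi}^{1/2}\Lambda_{\tilde\chi}(y).$$
Finally, $\Lambda$ and $\nabla$ are the restrictions of $\Lambda_{\tilde\chi}$ and $\nabla_{\tilde\chi}$ to the corner of $p$.

$(3)$ Take $\xi$ and $p$ as in $(2)$, and $a,b\in pBp$. Since $\nabla^{1/4}\Lambda(w^*)=J\nabla^{1/4}\Lambda(w)$, parts $(1)$ and $(2)$ give
$$\langle a\xi a^*,\Theta_T(x)(b\xi b^*)\rangle=\|\nabla^{1/4}\Lambda(a^*xb)\|^2=\langle b\xi b^*,\Theta_T(x^*)(a\xi a^*)\rangle.$$
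Given $\eta_1,\eta_2\in L^2(B)^+$, take $\xi=\eta_1+\eta_2$ and approximate. This yields
$$\langle\eta_1,\Theta_T(x)\eta_2\rangle=\langle\eta_2,\Theta_T(x^*)\eta_1\rangle\ge0.$$
The claims follow because the cone is self-dual, spans $L^2(B)$, and is fixed pointwise by $J_B$.
\end{proof}

We call a normal linear map $\Gamma:\tilde B\to\tilde B$ \emph{$T$-bounded} if there is a constant $C$ such that
$$\|\Gamma(y)\|\le C\|T(y^*y)\|^{1/2}\quad\text{and}\quad\|\Gamma(y^*)\|\le C\|T(y^*y)\|^{1/2},\qquad y\in\msN_T.$$
These maps will compensate for the lack of normality of a conditional expectation.

\begin{Prop}[Schur test]\label{schur}
Let $x=x^*\in\msA_T$ and $c>\|\Theta_T(x)\|$. There are entire functions $f_n:\C\to\tilde B$, $n\ge1$, such that:
\begin{enumerate}
\item[(a)] $f_n(\bar z)=f_n(z)^*$ and $\|f_n(z)\|\le e^{n^2(\im z)^2}\|x\|$ for all $z\in\C$;
\item[(b)] $T(f_n(z)^*f_n(z))\le c1$ whenever $\im z=-1/4$;
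\item[(c)] $\|\Gamma(f_n(0)-x)\|\to0$ for every $T$-bounded map $\Gamma$.
\end{enumerate}
\end{Prop}
\begin{proof}
Fix $\xi_0\in L^2(B)^+$, and put $p=s(\xi_0)$ and $x_p=pxp$. By Lemma \ref{theta}, $\Theta_T(x_p)$ is the compression of $\Theta_T(x)$ to $pL^2(B)p$. It is self-adjoint, preserves the cone, and has norm less than $c$. Therefore
$$\xi=\sum_{k\ge0}c^{-k}\Theta_T(x_p)^k\xi_0$$
is a positive vector with support $p$, and $c\xi-\Theta_T(x_p)\xi=c\xi_0\in L^2(B)^+$.

Let $\Lambda,\nabla,\sigma$ belong to the weight $\omega_{\xi,\xi}\circ T$ on $p\tilde Bp$. With $g_n(z)=n\pi^{-1/2}e^{-n^2z^2}$, define
$$x_{p,n}=\int_\R g_n(t)\sigma_t(x_p)\,dt,\qquad f_{p,n}(z)=\sigma_z(x_{p,n})=\int_\R g_n(t-z)\sigma_t(x_p)\,dt.$$
The functions $f_{p,n}$ are entire and satisfy (a).

We next prove (b) for $f_{p,n}$. Put $\zeta=\nabla^{1/4}\Lambda(x_p)$. For entire $b\in pBp$, \eqref{modular} and Lemma \ref{theta} give
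$$\|\zeta\sigma_{i/4}(b)\|^2=\|\nabla^{1/4}\Lambda(x_pb)\|^2=\langle\Theta_T(x_p)\xi,b\xi b^*\rangle\le c\langle\xi,b\xi b^*\rangle=c\|\xi\sigma_{i/4}(b)\|^2.$$
Thus $\|\zeta d\|\le\sqrt c\,\|\xi d\|$ for all entire $d\in pBp$. The set of vectors $\zeta$ with this property is closed and convex. It is invariant under $\nabla^{it}$, since
$$\|(\nabla^{it}\zeta)d\|=\|\zeta\sigma_{-t}(d)\|,\qquad\|\xi\sigma_{-t}(d)\|=\|\xi d\|.$$
Hence it contains
$$\int_\R g_n(t)\nabla^{it}\zeta\,dt=\Lambda(w),\qquad\text{where }w=f_{p,n}(-i/4).$$
Taking $d=\sigma_{i/2}(b)$, we obtain
$$T(w^*w)(\omega_{b\xi,b\xi})=\|\Lambda(wb)\|^2\le c\|b\xi\|^2$$
for all entire $b\in pBp$. The vectors $b\xi$ are dense in $L^2(pBp)$, and $T(w^*w)$ is lower semicontinuous on $(pBp)_*^+$. So $T(w^*w)\le cp$. Applying $\sigma_t$ gives (b) for $f_{p,n}$.

Now let $\Gamma$ be $T$-bounded with constant $C$. By (a) and (b), the function $\Gamma\circ f_{p,n}$ is bounded on the strip $|\im z|\le1/4$, and it has norm at most $C\sqrt c$ on both boundary lines. By the three lines theorem, the same bound holds on the whole strip. Cauchy's estimate then gives
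$$\|\Gamma(\sigma_t(x_{p,n})-x_{p,n})\|\le4C\sqrt c\,|t|,\qquad t\in\R.$$
Since $x_{p,n}\to x_p$ $\sigma$-weakly and $\Gamma$ is normal, this also holds with $x_p$ in place of $x_{p,n}$. Integrating against $g_n$, we find
\begin{equation}\label{uniform}
\|\Gamma(f_{p,n}(0)-x_p)\|\le4C\sqrt c/n.
\end{equation}

Finally, let $f_n$ be a pointwise $\sigma$-weak cluster point of $(f_{p,n})_p$ as the $\sigma$-finite projections $p$ increase to $1$. The bound in (a) is uniform in $p$, so $f_n$ is entire by Montel's theorem. Properties (a) and (b) pass to the limit. Since $x_p\to x$ $\sigma$-weakly, \eqref{uniform} gives (c).
\end{proof}

The next two lemmas concern an nsf weight $\theta$ on a von Neumann algebra $Q$, with modular data $\Lambda,\nabla,J,\sigma$. The first is an interpolation estimate that goes in the opposite direction to Proposition \ref{schur}.

\begin{Lem}\label{lines}
Let $y\in\msN_\theta\cap\msN_\theta^*$ and $c>0$. Let $h_n:\C\to Q$ be entire functions, each bounded on the strip $|\im z|\le1/4$. Suppose that $h_n(\bar z)=h_n(z)^*$, that $\theta(h_n(z)^*h_n(z))\le c$ for $\im z=-1/4$, and that $h_n(0)\to y$ $\sigma$-weakly. Then $\|\nabla^{1/4}\Lambda(y)\|^2\le c$.
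\end{Lem}
\begin{proof}
Take finitely many elements $a_j,b_j$ of the Tomita algebra of $\theta$, and put $w=\sum_ja_j\sigma_{-i}(b_j^*)$. The vectors $\Lambda(w)$ obtained in this way are dense in $L^2(Q)$. For $s\in\C$, define a normal functional
$$\omega_s(m)=\sum_j\langle\Lambda(\sigma_{\bar s}(a_j)),m\Lambda(\sigma_s(b_j))\rangle,\qquad m\in Q.$$
The map $s\mapsto\omega_s$ is entire and bounded on horizontal strips. By \eqref{modular},
\begin{align*}
\omega_s(m)&=\langle\nabla^{i\bar s}\Lambda(w),\Lambda(m)\rangle&&\text{if }m\in\msN_\theta,\\
\omega_s(m)&=\langle\Lambda(m^*),J\nabla^{i\bar s-1/2}\Lambda(w)\rangle&&\text{if }m^*\in\msN_\theta.
\end{align*}
The second formula is the first one with $a_j$ and $b_j$ exchanged, together with $\Lambda(\sigma_{-i}(w^*))=J\nabla^{-1/2}\Lambda(w)$.

Put $G_n(z)=\omega_{z+i/4}(h_n(z))$. The first formula gives $|G_n(z)|\le\sqrt c\,\|\Lambda(w)\|$ for $\im z=-1/4$. The second gives the same bound for $\im z=1/4$. By the three lines theorem, it holds at $z=0$. Letting $n\to\infty$, we obtain
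$$|\langle\Lambda(w),\nabla^{1/4}\Lambda(y)\rangle|=|\omega_{i/4}(y)|\le\sqrt c\,\|\Lambda(w)\|.\qedhere$$
\end{proof}

The second lemma is a form of the maximality principle of Pusz and Woronowicz \cite{Wor74,PW75}.

\begin{Lem}\label{maximal}
Let $\mathscr B\subseteq\msN_\theta\cap\msN_\theta^*$ be a $\sigma$-weakly dense $*$-subalgebra of $Q$ that is invariant under $(\sigma_t)$. Let $q$ be a Hermitian form on $\mathscr B$ with $|q(y,x)|^2\le\theta(yy^*)\theta(x^*x)$. Then $q(x,x)\le\|\nabla^{1/4}\Lambda(x)\|^2$ for all $x\in\mathscr B$.
\end{Lem}
\begin{proof}
The closure of $\Lambda(\mathscr B)$ is invariant under $Q$ and under $\nabla^{it}$. By the last identity in \eqref{modular}, it is also invariant under $J$. The projection onto it is therefore a central projection of $Q$. This projection acts as a unit on $\mathscr B$, so it equals $1$. Being dense and invariant under $\nabla^{it}$, the subspace $\Lambda(\mathscr B)\subseteq D(\nabla^{1/2})$ is a core for $\nabla^{1/2}$.

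Hence $q$ extends to a Hermitian form on $D(\nabla^{1/2})$ with $|q(\eta,\zeta)|\le\|\nabla^{1/2}\eta\|\,\|\zeta\|$. On the spectral subspace of $\nabla$ for $[1/k,k]$, it is represented by a bounded self-adjoint operator $X$ with $\|\nabla^{-1/2}X\|\le1$. On this subspace, $\nabla^{-1/4}X\nabla^{-1/4}$ is self-adjoint and similar to $\nabla^{-1/2}X$, so it has norm at most $1$. Thus $q(\zeta,\zeta)\le\|\nabla^{1/4}\zeta\|^2$ there. Letting $k\to\infty$ finishes the proof.
\end{proof}

We now bring in a conditional expectation $E:B\to A$.

\begin{Def}
An extension of $E$ consists of von Neumann algebras $\tilde A\subseteq\tilde B$ with $B\subseteq\tilde B$ and $A\subseteq\tilde A$, a conditional expectation $\tilde E:\tilde B\to\tilde A$ with $\tilde E|_B=E$, and an nsf operator valued weight $T$ from $\tilde B$ to $B$. We require that $T$ restricts to an nsf operator valued weight $S$ from $\tilde A$ to $A$, and that:
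\begin{enumerate}
\item[(E1)] $S(\tilde E(y))\le E(T(y))$ for every $y\in\tilde B^+$ with $T(y)$ bounded;
\item[(E2)] the $T$-bounded maps that commute with $\tilde E$ separate the points of $\tilde B$.
\end{enumerate}
\end{Def}

The \emph{trivial extension} is given by $\tilde E=E$ and $T=\id$. The direct sum of two extensions is again an extension, with $B$ embedded diagonally and $T(y_1\oplus y_2)=T_1(y_1)+T_2(y_2)$. It satisfies
\begin{equation}\label{sum}
\Theta_T(y_1\oplus y_2,x_1\oplus x_2)=\Theta_{T_1}(y_1,x_1)+\Theta_{T_2}(y_2,x_2),
\end{equation}
and likewise for $S$.

\begin{Prop}\label{norm}
Given an extension of $E$, a self-adjoint $x\in\msA_S$ and a unit vector $\xi\in L^2(A)^+$, we have $\langle\xi,\Theta_S(x)\xi\rangle\le\|\Theta_T(x)\|$.
\end{Prop}
\begin{proof}
Let $c>\|\Theta_T(x)\|$, and take $f_n$ as in Proposition \ref{schur}. If $\Gamma$ is $T$-bounded and commutes with $\tilde E$, then
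$$\Gamma(\tilde E(f_n(0))-x)=\tilde E(\Gamma(f_n(0)-x))\to0$$
in norm. By (E2), $x$ is the only $\sigma$-weak cluster point of the bounded sequence $\tilde E(f_n(0))$. So this sequence converges $\sigma$-weakly to $x$.

Put $e=s(\xi)$, let $\theta=\omega_{\xi,\xi}\circ S$ on $e\tilde Ae$, and let $h_n(z)=e\tilde E(f_n(z))e$. For $\im z=-1/4$, the Schwarz inequality and (E1) give
$$S(h_n(z)^*h_n(z))\le eS(\tilde E(f_n(z)^*f_n(z)))e\le eE(T(f_n(z)^*f_n(z)))e\le ce.$$
Lemma \ref{lines} and Lemma \ref{theta}(2) now yield $\langle\xi,\Theta_S(x)\xi\rangle=\|\nabla_\theta^{1/4}\Lambda_\theta(exe)\|^2\le c$.
\end{proof}

\begin{Theorem}\label{abstract}
Given an extension of $E$, there is a ucp map $F:B(L^2(B))\to B(L^2(A))$ such that
$$F(\pi_B(a))=\pi_A(a),\qquad F(\rho_B(a))=\rho_A(a),\qquad F(\Theta_T(y,x))=\Theta_S(y,x)$$
for all $a\in A$ and $x,y\in\msA_S$.
\end{Theorem}
\begin{proof}
Replace the extension by its direct sum with the trivial one. For $a\in A$, write $\underline a=0\oplus a\in\msA_S$. Then $\Theta_T(\underline b,\underline a)=\pi_B(a)\rho_B(b^*)$, and similarly for $S$. It therefore suffices to find a completely positive map that satisfies the last of the three identities.

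Fix a unit vector $\xi\in L^2(A)^+$, and put $q_0(y,x)=\langle\xi,\Theta_S(y,x)\xi\rangle$. We first construct a state $\Psi$ on $B(L^2(B))$ with $\Psi(\Theta_T(y,x))=q_0(y,x)$ for all $x,y\in\msA_S$.

\emph{Step 1: a state that dominates $q_0$.} Let $x_1,\dots,x_k\in\msA_S$ be self-adjoint and let $\lambda>0$. Apply Proposition \ref{norm} to $x_1\oplus\dots\oplus x_k\oplus\sqrt\lambda\,\underline1$ in the $(k+1)$-fold direct sum of the extension. By \eqref{sum},
$$\sum_jq_0(x_j,x_j)+\lambda\le\Big\|\sum_j\Theta_T(x_j)+\lambda1\Big\|.$$
Taking $\lambda$ large, we see that the spectrum of the self-adjoint operator $\sum_j(\Theta_T(x_j)-q_0(x_j,x_j)1)$ meets $[0,\infty)$. These operators thus form a convex cone that is disjoint from the open cone of negative invertible operators. By the Hahn--Banach theorem, there is a state $\Psi$ with
\begin{equation}\label{dominate}
\Psi(\Theta_T(x))\ge q_0(x,x),\qquad x=x^*\in\msA_S.
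\end{equation}

By Lemma \ref{theta}(3), $J_B\Theta_T(x)^*J_B=\Theta_T(x^*)$ for all $x\in\msA_S$. Averaging $\Psi$ with the state $X\mapsto\Psi(J_BX^*J_B)$ therefore preserves \eqref{dominate}. After doing so, the form $q(y,x)=\Psi(\Theta_T(y,x))$ satisfies $q(x,x)=q(x^*,x^*)$. The form $q_0$ has the same property.

Let $x=x_1+ix_2$ with $x_1,x_2$ self-adjoint. Sesquilinearity gives $q(x,x)=q(x_1,x_1)+q(x_2,x_2)$, and likewise for $q_0$. So $q$ is Hermitian, and $q-q_0$ is positive semidefinite on $\msA_S$.

\emph{Step 2: equality.} Since $(q-q_0)(\underline1,\underline1)=0$, the Cauchy--Schwarz inequality shows that $q-q_0$ vanishes whenever one argument is $\underline1$. Hence
$$\Psi(\pi_B(a))=\Psi(\rho_B(a))=\omega_{\xi,\xi}(a),\qquad a\in A.$$
Put $e=s(\xi)$, and let $\theta=\omega_{\xi,\xi}\circ S$ on $e\tilde Ae$. The projections $\pi_B(e)$ and $\rho_B(e)$ have $\Psi$-value $1$. So $q(y,x)=q(eye,exe)$ by Lemma \ref{theta}(1).

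For $x,y\in e\msA_Se$, we have
$$|q(y,x)|^2\le\Psi(R_y^*R_y)\Psi(L_x^*L_x)=\Psi(\rho_B(S(yy^*)))\,\Psi(\pi_B(S(x^*x)))=\theta(yy^*)\theta(x^*x).$$
Lemma \ref{maximal} applies to $\mathscr B=e\msA_Se$. Together with Lemma \ref{theta}(2), it gives $q(x,x)\le q_0(x,x)$ for all $x\in\msA_S$. Hence $q=q_0$.

\emph{Step 3: construction of $F$.} Let $(\Pi,\Omega)$ be the GNS-construction of $\Psi$. Let $z_\xi$ be the projection onto the closed linear span of $A\xi A$. Since $\Psi(\pi_B(a)\rho_B(b))=\langle\xi,a\xi b\rangle$, there is a partial isometry $v$ with initial projection $z_\xi$ such that
$$v(a\xi b)=\Pi(\pi_B(a)\rho_B(b))\Omega,\qquad a,b\in A.$$
Put $F_\xi=v^*\Pi(\,\cdot\,)v$. For $a,b,a',b'\in A$, Lemma \ref{theta}(1) and $q=q_0$ give
$$\langle a\xi b,F_\xi(\Theta_T(y,x))(a'\xi b')\rangle=q(by{b'}^*,a^*xa')=\langle a\xi b,\Theta_S(y,x)(a'\xi b')\rangle.$$
Thus $F_\xi(\Theta_T(y,x))=z_\xi\Theta_S(y,x)z_\xi$. Direct the unit vectors $\xi\in L^2(A)^+$ by their supports. Then $z_\xi\to1$ strongly, and any pointwise $\sigma$-weak cluster point $F$ of the completely positive contractions $F_\xi$ is as required.
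\end{proof}

\section{Equivalence of amenability and strong amenability}

In this section, $\G$ is an arbitrary locally compact quantum group. We apply Theorem \ref{abstract} to crossed products.

\begin{Theorem}\label{strong}
For an inclusion $(A,\alpha)\subseteq(B,\beta)$ of $\G$-$W^*$-algebras, the following are equivalent:
\begin{enumerate}
\item The inclusion is $\G$-amenable.
\item The inclusion is strongly $\G$-amenable.
\item There is a ucp map $F:B(L^2(B))\to B(L^2(A))$ with
$$F(\pi_B(a))=\pi_A(a),\qquad F(\rho_B(a))=\rho_A(a),\qquad(F\otimes\id)(U_\beta)=U_\alpha,\qquad a\in A.$$
\end{enumerate}
\end{Theorem}
\begin{proof}
$(2)\Rightarrow(1)$ is \cite[Theorem 4.3]{DCDR24}.

$(3)\Rightarrow(2)$ The algebras $\pi_B(A)$ and $\rho_B(A)$ lie in the multiplicative domain of $F$. So the contraction $F$ maps $\sum_j\pi_B(a_j)U_\beta(\omega_j)\rho_B(b_j)$ to $\sum_j\pi_A(a_j)U_\alpha(\omega_j)\rho_A(b_j)$ for all $a_j,b_j\in A$ and $\omega_j\in L^1(\G)$.

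$(1)\Rightarrow(3)$ Let $E:B\to A$ be an equivariant conditional expectation. Put
$$\tilde A=A\rtimes\G,\qquad\tilde B=B\rtimes\G,\qquad\tilde E=(E\otimes\id)|_{\tilde B},$$
and identify $B$ with $\beta(B)$. Then $\tilde E$ is a conditional expectation onto $\tilde A$ that extends $E$. The operator valued weight $T$ of Subsection \ref{crossed} restricts to the corresponding operator valued weight $S$ of $(A,\alpha)$.

We check (E1) and (E2). For $\omega\in L^1(\check\G)$, the normal map $\Gamma_\omega=(\id\otimes\omega)\hat\beta$ commutes with $\tilde E$. For $y\in\tilde B^+$ and $\mu\in\tilde B_*^+$,
$$T(y)(\mu)=\sup\{\mu(\Gamma_\omega(y)):\omega\in L^1(\check\G)^+,\ \omega\le\check\Phi\}.$$
If $T(y)$ is bounded and $0\le\omega\le\check\Phi$, then
$$\Gamma_\omega(\tilde E(y))=\tilde E(\Gamma_\omega(y))\le\tilde E(T(y))=E(T(y)).$$
Taking the supremum over $\omega$ gives (E1).

Next, let $\eta,\zeta\in\check J\check\Lambda(\msN_{\check\Phi})$. On $\check M$, the functionals $\omega_{\eta,\eta}$ and $\omega_{\zeta,\zeta}$ are dominated by $C\check\Phi$ for some $C$. For $\Gamma=\Gamma_{\omega_{\eta,\zeta}}$ and $y\in\msN_T$, we get
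$$\Gamma(y)^*\Gamma(y)\le\|\eta\|^2\,\Gamma_{\omega_{\zeta,\zeta}}(y^*y)\le C\|\eta\|^2\,T(y^*y).$$
Since $\Gamma(y^*)^*=\Gamma_{\omega_{\zeta,\eta}}(y)$, the map $\Gamma$ is $T$-bounded. These functionals $\omega_{\eta,\zeta}$ are total in $L^1(\check\G)$, and $\hat\beta$ is injective. This proves (E2).

Let $F$ be the map provided by Theorem \ref{abstract}. Take $\check x,\check y\in\msN_{\check\Phi}\cap\msN_{\check\Phi}^*$, and put $\zeta=\check\Lambda(\check x)$ and $\eta=\check J\check\Lambda(\check y^*)$. By left invariance of $\check\Phi$, the elements $1\otimes\check x$ and $1\otimes\check y$ lie in $\msA_S$. By \eqref{vaes},
$$L_{1\otimes\check x}\xi=\xi\otimes\zeta,\qquad R_{1\otimes\check y}\xi=U_\beta(\xi\otimes\eta),\qquad\xi\in L^2(B).$$
Therefore
$$\Theta_T(1\otimes\check y,1\otimes\check x)=(\id\otimes\omega_{\eta,\zeta})(U_\beta^*),$$
and in the same way $\Theta_S(1\otimes\check y,1\otimes\check x)=(\id\otimes\omega_{\eta,\zeta})(U_\alpha^*)$. The vectors $\eta$ and $\zeta$ range over dense subspaces of $L^2(\G)$. So $(F\otimes\id)(U_\beta^*)=U_\alpha^*$, which proves $(3)$.
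\end{proof}

\begin{Cor}\label{duality}
A locally compact quantum group $\G$ is amenable if and only if $\check\G$ (equivalently, $\hat\G$) is coamenable.
\end{Cor}
\begin{proof}
An invariant mean is an equivariant conditional expectation $M\to\C$. Theorem \ref{strong} then gives a state $F$ on $B(L^2(\G))$ with $(F\otimes\id)(V)=1$. Its restriction to $C_0(\check\G)$ shows that $\check\G$ is coamenable. The converse is in \cite{BT03}.
\end{proof}

Applying Theorem \ref{strong} to the three inclusions of Subsection \ref{corr}, we obtain the following. Its last part is an equivariant version of Connes' theorem that injectivity and semidiscreteness coincide.

\begin{Cor}\label{actions}
For every $\G$-$W^*$-algebra, each of the properties $\G$-amenability, inner $\G$-amenability and $\G$-injectivity is equivalent to its strong version.
\end{Cor}

\section{Equivariant injectivity of coideal von Neumann algebras}

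Let $\G$ be a locally compact quantum group. Let $N=L^\infty(\K\backslash\G)\subseteq M$ be a von Neumann subalgebra with $\Delta(N)\subseteq N\ovot M$. Its dual coideals are
$$\hat N=N'\cap\hat M,\qquad\check N=L^\infty(\check\K)=\check J\hat N\check J\subseteq\check M.$$

\begin{Def}
We call $N$
\begin{itemize}
\item complemented if there is a $\G$-equivariant conditional expectation $M\to N$;
\item relatively amenable if there is a $\G$-equivariant ucp map $M\to N$;
\item tempered if the unitary implementation $U_N$ of $\Delta|_N$ satisfies $\|U_N(\omega)\|\le\|V(\omega)\|$ for all $\omega\in L^1(\G)$.
\end{itemize}
The same terms apply to $\check N$, with $\check\G$ in place of $\G$.
\end{Def}

We use two results of De Ro, both valid for arbitrary $\G$.
\begin{enumerate}
\item[(M1)] The Hilbert space $L^2(\G)$, with $\pi=\Delta_l^{-1}$, $\rho(\check y)=\check J\check y^*\check J$ and the representation $\check V$, is a $\check\G$-Morita correspondence between $N\rtimes\G$ and $\check N$. In particular, $\Delta_l^{-1}(N\rtimes\G)=\hat N'$ \cite[Proposition 3.12]{DR24b}.
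\item[(M2)] $N$ is inner $\G$-amenable if and only if $\check N$ is $\check\G$-amenable, and $N$ is $\G$-injective if and only if $\check N$ is $\check\G$-injective \cite[Corollary 4.4]{DR24b}.
\end{enumerate}

The first lemma moves a conditional expectation across a Morita correspondence. Its proof uses a cocycle of the kind that appears in \cite[Theorem 3.8]{DR24b}.

\begin{Lem}\label{transfer}
Let $(\mcH,\pi,\rho,U)$ be a $\G$-Morita correspondence between $(A,\alpha)$ and $(B,\beta)$. Suppose there is a conditional expectation $\mcE:B(\mcH)\to\pi(A)$ that is equivariant for the action implemented by $U$. Then there is a conditional expectation $B(L^2(B))\to B$ that is equivariant for the action implemented by $U_\beta$.
\end{Lem}
\begin{proof}
Replace $\mcH,\rho,U,\mcE$ by $\ell^2(I)\otimes\mcH$, $1\otimes\rho$, $U_{23}$, $\id\otimes\mcE$ for a large set $I$. Then $\mcE$ is an equivariant conditional expectation onto $\rho(B)'$. Since $\rho$ is faithful, there is an isometry $v:L^2(B)\to\mcH$ that intertwines $\rho_B$ and $\rho$. The formula
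$$\mcE_0(z)=v^*\mcE(vzv^*)v$$
defines a conditional expectation of $B(L^2(B))$ onto $\rho_B(B)'=B$.

Put $P=(v\otimes1)U_\beta(v^*\otimes1)U^*$. The covariance relations for $\rho$ and $\rho_B$ show that $P\in\rho(B)'\ovot M$. So $P$ lies in the multiplicative domain of $\mcE\otimes\id$, and is fixed by this map. Moreover,
$$PU(v\otimes1)=(v\otimes1)U_\beta,\qquad(v^*\otimes1)PU=U_\beta(v^*\otimes1).$$
Hence
\begin{align*}
(\mcE_0\otimes\id)(U_\beta(z\otimes1)U_\beta^*)&=(v^*\otimes1)\,(\mcE\otimes\id)\big(PU(vzv^*\otimes1)U^*P^*\big)\,(v\otimes1)\\
&=(v^*\otimes1)PU(\mcE(vzv^*)\otimes1)U^*P^*(v\otimes1)\\
&=U_\beta(\mcE_0(z)\otimes1)U_\beta^*.\qedhere
\end{align*}
\end{proof}

The second lemma expresses relative amenability of $\check N$ in terms of the basic construction $(JNJ)'$.

\begin{Lem}\label{basic}
If $\check N$ is relatively amenable, there is a ucp map $\Upsilon:B(L^2(\G))\to(JNJ)'$ that is the identity on $M$ and satisfies $(\Upsilon\otimes\id)\Delta_r=\Delta_r\Upsilon$.
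\end{Lem}
\begin{proof}
The map $\kappa(z)=\check\Delta_l(uzu)$ is an isomorphism of $B(L^2(\G))$ onto $\check M\rtimes\check\G$. It satisfies
$$\kappa(x)=1\otimes uxu\quad(x\in M),\qquad\kappa(\hat x)=\check\Delta(u\hat xu)\quad(\hat x\in\hat M).$$
Since $u\check Nu=J\hat NJ$, it follows that
$$\kappa^{-1}(\check N\rtimes\check\G)=(J\hat NJ\cup M)''\subseteq(JNJ)'.$$
Given an equivariant ucp map $\phi:\check M\to\check N$, put $\Upsilon=\kappa^{-1}\circ(\phi\otimes\id)\circ\kappa$. This map takes values in $(JNJ)'$ and fixes $M$ pointwise.

Let $Y=(u\otimes1)V(u\otimes1)\in\hat M\ovot M$. We claim that
$$(\kappa\otimes\id)\Delta_r(z)=Y_{23}(\kappa(z)\otimes1)Y_{23}^*.$$
For $z\in M$, both sides equal $1\otimes(u\otimes1)\Delta(z)(u\otimes1)$. For $z\in\hat M$, both sides equal $\kappa(z)\otimes1$, because $\hat M$ and $\check M$ commute. These two algebras $M$ and $\hat M$ generate $B(L^2(\G))$, so the claim holds. Since $\phi\otimes\id\otimes\id$ commutes with $\Ad Y_{23}$, the map $\Upsilon$ is equivariant.
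\end{proof}

\begin{Theorem}\label{main}
Let $\G$ be a locally compact quantum group and $N\subseteq L^\infty(\G)$ a right coideal von Neumann algebra. The following are equivalent:
\begin{enumerate}
\item $\check N$ is injective and $\check\G$-amenable.
\item $\check N$ is $\check\G$-injective.
\item $\check N$ is injective and $N$ is inner $\G$-amenable.
\item $N$ is $\G$-injective.
\item $N$ is complemented and $\check N$ is relatively amenable.
\item $N$ is complemented and $\check N$ is tempered.
\item $N$ and $\check N$ are both complemented.
\end{enumerate}
In $(1)$--$(4)$, each equivariant property may be replaced by its strong version. In $(5)$ and $(6)$, the roles of $N$ and $\check N$ may be exchanged.
\end{Theorem}
\begin{proof}
Conditions $(1)$--$(4)$ are equivalent by (M2) and \cite[Proposition 3.10]{DR24a}. The statement about strong versions is Corollary \ref{actions}. If $(2)$ and $(4)$ hold, then extending the identity maps of $N$ and $\check N$ gives $(7)$.

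$(7)\Rightarrow(6)$ Apply Theorem \ref{strong} to the $\check\G$-inclusion $\check N\subseteq\check M$. We obtain a ucp map that sends $\check V(\omega)$ to $U_{\check N}(\omega)$ for every $\omega\in L^1(\check\G)$. So $\check N$ is tempered.

In the remaining two implications, $N$ is complemented, say by $E:M\to N$. By (M1) and Subsection \ref{crossed},
$$\mcE=\Delta_l^{-1}\circ(E\otimes\id)\circ\Delta_l:B(L^2(\G))\to\hat N'$$
is a conditional expectation that is equivariant for $\check\Delta_r$.

$(6)\Rightarrow(5)$ Apply Lemma \ref{transfer} to $\mcE$ and the correspondence in (M1). This gives a conditional expectation $\mcE_0:B(L^2(\check N))\to\check N$ that is equivariant for the action implemented by $U_{\check N}$.

Since $\check N$ is tempered, $\check V(\omega)\mapsto U_{\check N}(\omega)$ extends to a $*$-homomorphism between the $C^*$-algebras generated by these operators. By Arveson's theorem, it extends further to a completely positive contraction $F_0:B(L^2(\G))\to B(L^2(\check N))$. The element $(F_0\otimes\id)(\check V)=U_{\check N}$ is unitary. Hence $F_0$ is unital, and $\check V$ lies in the multiplicative domain of $F_0\otimes\id$. So $F_0$ is equivariant, and $\mcE_0\circ F_0|_{\check M}$ shows that $\check N$ is relatively amenable.

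$(5)\Rightarrow(3)$ The existence of $\mcE$ shows that $\hat N'$ is injective. Hence so are $\hat N$ and $\check N$.

Apply Theorem \ref{strong} to $N\subseteq M$, and let $F:B(L^2(\G))\to B(L^2(N))$ be the resulting map. Since $JNJ=\rho_M(N)$ lies in the multiplicative domain of $F$,
$$F((JNJ)')\subseteq\rho_N(N)'=N.$$
Since $V$ lies in the multiplicative domain of $F\otimes\id$,
$$(F\otimes\id)\Delta_r(z)=U_N(F(z)\otimes1)U_N^*=\Delta(F(z)),\qquad z\in(JNJ)'.$$
With $\Upsilon$ as in Lemma \ref{basic}, the composition $F\circ\Upsilon$ is therefore an equivariant conditional expectation $(B(L^2(\G)),\Delta_r)\to(N,\Delta)$. Consequently,
$$\Delta\circ F\circ\Upsilon\circ\Delta_l^{-1}:N\rtimes\G\to\Delta(N)$$
is a conditional expectation that is equivariant for the adjoint action. So $N$ is inner $\G$-amenable.

It remains to justify exchanging $N$ and $\check N$. This rests on biduality for coideals, cf.\ \cite{KS14}. If $x\in M\cap\hat N'$, then by (M1) the element $\Delta(x)$ lies in $N\rtimes\G$. It is fixed by the dual action, so $x\in N$. Thus $M\cap\hat N'=N$, and the dual coideal of $\check N$ is
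$$J(\check N'\cap M)J=J\check JN\check JJ=uNu.$$
Under the identification of $\G$ with the dual of $\check\G$, this is $N$. Condition $(7)$ is symmetric, so we may apply what we have proved to the pair $(\check\G,\check N)$.
\end{proof}

\begin{Rem}
Suppose that $\G$ is compact. An equivariant conditional expectation $M\to N$ preserves the Haar state, and so is normal. Hence $N$ is complemented exactly when $\K$ is a compact quasi-subgroup, see \cite[Section 2.4]{AK24}. Since $\check N$ is a product of matrix algebras, it is injective. Thus Theorem \ref{main} contains Theorem \ref{compact}.

The additional conditions cannot be omitted in general. Let $\G$ be a non-amenable discrete group and $N=\C$. Then $\check N=\check M$ is relatively amenable, tempered and complemented. The canonical trace shows that $N$ is inner $\G$-amenable. However, $N$ is not $\G$-injective.
\end{Rem}

Let now $\Hh$ be a Vaes-closed quantum subgroup of $\G$, with left translation action $\Delta^{\Hh,\G}:M\to L^\infty(\Hh)\ovot M$. Its fixed point algebra $L^\infty(\Hh\backslash\G)$ is a coideal, with dual coideal $L^\infty(\check\Hh)$.

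\begin{Cor}\label{subgroup}
If $\Hh$ is amenable, then the following properties of $L^\infty(\check\Hh)\subseteq L^\infty(\check\G)$ are equivalent: relative amenability, temperedness, being complemented, and $\check\G$-injectivity.
\end{Cor}
\begin{proof}
If $m$ is an invariant mean on $L^\infty(\Hh)$, then $(m\otimes\id)\Delta^{\Hh,\G}$ is an equivariant conditional expectation onto $L^\infty(\Hh\backslash\G)$ \cite[Remark 4.3]{DR24b}. Now apply Theorem \ref{main}.
\end{proof}

If $\G$ is compact, then $\Hh$ is automatically amenable, and by \cite[Corollary 4.8]{DR24b} these properties amount to coamenability of $\Hh\backslash\G$. If $\Hh$ is trivial, the equivalence of the first two is Corollary \ref{duality} for $\check\G$.

\begin{Rem}
Let $H$ be a closed subgroup of a locally compact group $G$. The coideal $L^\infty(H\backslash G)$ is complemented if and only if $H$ is amenable. It is relatively amenable if and only if $H$ is relatively amenable in $G$ in the sense of Caprace and Monod \cite{CM14}. Its dual coideal is always relatively amenable, because $\check G$ is amenable. Theorem \ref{main} therefore shows that $H$ is amenable if and only if it is relatively amenable and its group von Neumann algebra is complemented in that of $G$. Whether the last condition is redundant for classical groups is the question raised in \cite{CM14}. We do not settle it here.
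\end{Rem}

\begin{thebibliography}{DCDR25}
\bibitem[AK24]{AK24} B. Anderson-Sackaney and F. Khosravi, Topological boundaries of representations and coideals, \emph{Adv. Math.} (2024), 109830.
\bibitem[BC22]{BC22} A. Bearden and J. Crann, Amenable dynamical systems over locally compact groups, \emph{Ergodic Theory Dynam. Systems} \textbf{42} (2022), 2468--2508.
\bibitem[BMO20]{BMO20} J. Bannon, A. Marrakchi and N. Ozawa, Full factors and co-amenable inclusions, \emph{Comm. Math. Phys.} \textbf{378} (2020), 1107--1121.
\bibitem[BT03]{BT03} E. B\'edos and L. Tuset, Amenability and co-amenability for locally compact quantum groups, \emph{Internat. J. Math.} \textbf{14} (2003), 865--884.
\bibitem[CDK26]{CDK26} J. Crann, J. De Ro and J. Krajczok, Actions of quantum groups on dual operator spaces and their crossed products, arXiv:2609.02822.
\bibitem[CM14]{CM14} P.-E. Caprace and N. Monod, Relative amenability, \emph{Groups Geom. Dyn.} \textbf{8} (2014), 747--774.
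\bibitem[DCDR24]{DCDR24} K. De Commer and J. De Ro, Approximation properties for dynamical W$^*$-correspondences, \emph{Adv. Math.} \textbf{458} (2024), 109958.
\bibitem[DCDR25]{DCDR25} K. De Commer and J. De Ro, Amenable actions of compact and discrete quantum groups on von Neumann algebras, \emph{J. Funct. Anal.} \textbf{289} (2025), 110973.
\bibitem[DR24a]{DR24a} J. De Ro, Equivariant injectivity of crossed products, \emph{J. Operator Theory}; arXiv:2312.10738.
\bibitem[DR24b]{DR24b} J. De Ro, Morita theory for dynamical von Neumann algebras, arXiv:2410.17407.
\bibitem[DR26]{DR26} J. De Ro, Quantum hypergroups arising from ergodic coactions, arXiv:2605.08459.
\bibitem[EN96]{EN96} M. Enock and R. Nest, Irreducible inclusions of factors, multiplicative unitaries, and Kac algebras, \emph{J. Funct. Anal.} \textbf{137} (1996), 466--543.
\bibitem[Gag65]{Gag65} E. Gagliardo, On integral transformations with positive kernel, \emph{Proc. Amer. Math. Soc.} \textbf{16} (1965), 429--434.
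\bibitem[Haa79]{Haa79} U. Haagerup, Operator valued weights in von Neumann algebras I, II, \emph{J. Funct. Anal.} \textbf{32} (1979), 175--206, and \textbf{33} (1979), 339--361.
\bibitem[Haa93]{Haa93} U. Haagerup, Self-polar forms, conditional expectations and the weak expectation property for $C^*$-algebras, unpublished manuscript (1993).
\bibitem[KKSV22]{KKSV22} M. Kalantar, P. Kasprzak, A. Skalski and R. Vergnioux, Noncommutative Furstenberg boundary, \emph{Anal. PDE} \textbf{15} (2022), 795--842.
\bibitem[KS14]{KS14} P. Kasprzak and P.M. So{\l}tan, Embeddable quantum homogeneous spaces, \emph{J. Math. Anal. Appl.} \textbf{411} (2014), 574--591.
\bibitem[KV03]{KV03} J. Kustermans and S. Vaes, Locally compact quantum groups in the von Neumann algebraic setting, \emph{Math. Scand.} \textbf{92} (2003), 68--92.
\bibitem[Pis95]{Pis95} G. Pisier, Projections from a von Neumann algebra onto a subalgebra, \emph{Bull. Soc. Math. France} \textbf{123} (1995), 139--153.
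\bibitem[PW75]{PW75} W. Pusz and S.L. Woronowicz, Functional calculus for sesquilinear forms and the purification map, \emph{Rep. Math. Phys.} \textbf{8} (1975), 159--170.
\bibitem[Tak03]{Tak03} M. Takesaki, \emph{Theory of Operator Algebras II}, Springer, Berlin (2003).
\bibitem[Tom06]{Tom06} R. Tomatsu, Amenable discrete quantum groups, \emph{J. Math. Soc. Japan} \textbf{58} (2006), 949--964.
\bibitem[Vae01]{Vae01} S. Vaes, The unitary implementation of a locally compact quantum group action, \emph{J. Funct. Anal.} \textbf{180} (2001), 426--480.
\bibitem[Wor74]{Wor74} S.L. Woronowicz, Selfpolar forms and their applications to the $C^*$-algebra theory, \emph{Rep. Math. Phys.} \textbf{6} (1974), 487--495.
\end{thebibliography}

\end{document}
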